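\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage[margin=60pt]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Recurrence and transience of the true self-avoiding walk]
{Recurrence and transience of the stationary ``true'' self-avoiding walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ngoc and Nguyen [arXiv:2609.11046] classified recurrence and transience for non-Markovian walks whose drift is bounded by a prescribed function of position and time. We consider a walk whose time-dependent drift is produced by its own past and obeys no such bound. This is the ``true'' self-avoiding walk of Amit, Parisi and Peliti on $\Z^d$, run in continuous time and started from its stationary local time profile. For every strength of the interaction, we prove that it is recurrent in the critical dimension $d=2$ and transient for $d\ge3$. In the plane, we also show that the expected time spent at the origin up to time $t$ is at most of order $\sqrt{\log t}$, which is the order suggested by the conjectured superdiffusive scaling, and that the expected range lies between constant multiples of $t/\sqrt{\log t}$ and $t/\log\log t$.
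\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Model description and main results}

We write $|x|$ for the maximum norm of $x\in\Z^d$, and $x\sim y$ when $x$ and $y$ are nearest neighbours. Let $B_n:=\{x:|x|\le n\}$. Every edge $e=(x,y)$ is given a fixed orientation, and $\nabla_eg:=g(y)-g(x)$. For functions on edges, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ are the $\ell^2$ inner product and norm. A \textit{profile} is a function $\varphi:\Z^d\to\R$, considered up to an additive constant. Its translates are $\tau_x\varphi:=\varphi(x+\cdot)$.

Fix a rate function $w:\R\to(0,\infty)$, and set $w_{xy}(\varphi):=w(\varphi(x)-\varphi(y))$ for $x\sim y$. The \textit{true self-avoiding walk} with initial profile $\varphi$ is the continuous-time process $(X_t)_{t\ge0}$ which, when at $x$ at time $t$, jumps to each neighbour $y$ at rate $w_{xy}(\varphi_t)$, where
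\[
\varphi_t:=\varphi+\ell_t,\qquad \ell_t(x):=\int_0^t\1_{\{X_u=x\}}\,{\rm d}u .
\]
Let $P_x^\varphi$ be its law when $X_0=x$, and let $R_t$ be the number of vertices visited up to time $t$. The pair $(X_t,\varphi_t)$ is a Markov process, but $(X_t)$ is not. The main example is $w(u)=e^{\beta u}$ with $\beta>0$. In this case, a jump at time $t$ leads to $y$ with probability proportional to $e^{-\beta\varphi_t(y)}$. We call the walk
\begin{itemize}
\item \textit{recurrent} if almost surely it visits every vertex at arbitrarily large times,
\item \textit{transient} if almost surely $|X_t|\to\infty$.
\end{itemize}

Recurrence criteria in terms of the drift go back to Lamperti \cite{Lamperti}. Menshikov and Volkov \cite{MV} introduced walks with the time-dependent drift $\rho x^\alpha/t^\beta$, and Gradinaru and Offret \cite{GO} studied the corresponding diffusion in a time-dependent potential. Ngoc and Nguyen \cite{NN} recently completed the classification of these walks for $-1<\alpha<1$ and removed the Markov assumption. All these criteria rest on a pointwise bound for the conditional drift. The true self-avoiding walk also moves in a time-dependent potential, but the potential is its own local time. Its drift stays of order one and has no fixed direction, so a different method is needed.

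The model was introduced, in discrete time, by Amit, Parisi and Peliti \cite{APP}, who predicted that its critical dimension is two. On $\Z$, limit theorems on the scale $t^{2/3}$ were proved by T\'oth \cite{Toth} for edge repulsion and by T\'oth and Vet\H{o} \cite{TVeto} for the present version. A version on trees is studied in \cite{Nguyen}.

For $d\ge2$, the rigorous theory concerns the walk started from a random profile which is stationary as seen from the walker. This approach was developed by Tarr\`es, T\'oth and Valk\'o \cite{TTV} for the self-repelling Brownian polymer, which is the analogue of the model in continuous space. Horv\'ath, T\'oth and Vet\H{o} \cite{HTV} carried it over to the lattice. For $d\ge3$, they obtained diffusive bounds, and a central limit theorem for a special class of rates. For the planar polymer, T\'oth and Valk\'o \cite{TValko} showed that the mean square displacement lies between $t\log\log t$ and $t\log t$, in the sense of Laplace transforms. The conjectured order is $t\sqrt{\log t}$; see \cite{TValko}, and \cite{CG} for the weak coupling regime.

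To our knowledge, none of these works decides whether the walk returns to its starting point. A planar walk with stationary ergodic increments is recurrent if it satisfies a central limit theorem on the diffusive scale \cite{Conze,Schmidt}, but that criterion cannot apply to a superdiffusive walk. Our aim is to decide between recurrence and transience in every dimension $d\ge2$, in the stationary setting and with no smallness assumption on the interaction. We assume that $w$ is continuously differentiable and satisfies the following conditions.
\begin{itemize}
\item[(H1)] There exists $\kappa>0$ such that $w'(u)+w'(-u)\ge\kappa$ for all $u\in\R$.
\item[(H2)] There exists $K<\infty$ such that $w(u)+|w'(u)|\le Ke^{K|u|}$ for all $u\in\R$.
\end{itemize}
Both hold for $w(u)=e^{\beta u}$ and every $\beta>0$. Define
\[
r(u):=w(u)-w(-u),\qquad s(u):=\frac{w(u)+w(-u)}2,\qquad V(u):=\int_0^ur(v)\,{\rm d}v.
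\]
Then $V$ is even and $V''\ge\kappa$. The function $s$ is positive and continuous, and $s(u)\ge|r(u)|/2\ge\kappa|u|/2$. Hence $\inf s>0$.

Let $\mu_L$ be the probability measure on profiles on the torus $(\Z/L\Z)^d$ with density proportional to $\exp(-\sum_eV(\nabla_e\varphi))$. We regard these as periodic profiles on $\Z^d$, and fix any weak limit point $\mu$ of $(\mu_L)$ as $L\to\infty$. This is a gradient Gibbs measure, and it is the Gaussian free field when $r$ is linear. The \textit{stationary} walk has law
\[
\P:=\int\mu({\rm d}\varphi)\,P_0^\varphi .
\]
We write $\E$ for the corresponding expectation, also for functions of $\varphi$ alone. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $d$ and $w$.

Our main result treats the critical dimension. It allows a deterministic perturbation $\psi$ of the initial profile, and $\psi=0$ gives the stationary walk.

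\begin{theorem}\label{thm:rec}
Let $d=2$, and suppose that \textup{(H1)} and \textup{(H2)} hold. Let $\psi:\Z^2\to\R$ satisfy $\|\nabla\psi\|<\infty$. Then, for $\mu$-almost every $\varphi$, the walk is recurrent under $P_0^{\varphi+\psi}$.
\end{theorem}

For example, take $w(u)=e^{\beta u}$ and $\psi(x)=-(\log(2+|x|))^{\vartheta}$ with $0<\vartheta<1/2$. The outward drift produced by $\psi$ makes the Markov chain with rates $w_{xy}(\psi)$ transient, since its conductances grow faster than $\log^2|x|$. The self-avoiding walk remains recurrent under this perturbation. On the other hand, when $r$ is linear, an arbitrarily small Lamperti drift of order $1/|x|$ destroys recurrence; see Remark~\ref{rem:lamperti}.

In higher dimensions, the total time spent at the origin has a Gaussian tail bound.

\begin{theorem}\label{thm:trans}
Let $d\ge3$, and suppose that \textup{(H1)} and \textup{(H2)} hold. Let $\psi:\Z^d\to\R$ satisfy $\|\nabla\psi\|<\infty$. Then, for $\mu$-almost every $\varphi$, the walk is transient under $P_0^{\varphi+\psi}$. Moreover, for all $a,t>0$,
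\[
\P(\ell_\infty(0)>a)\le2e^{-ca^2}\quad\text{and}\quad \E R_t\ge ct .
\]
\end{theorem}

The last result shows that the planar walk, although recurrent, returns much less often than simple random walk.

\begin{theorem}\label{thm:range}
Let $d=2$, and suppose that \textup{(H1)} and \textup{(H2)} hold. Then, for all $t\ge16$,
\[
c\log\log t\le\E\ell_t(0)\le C\sqrt{\log t}
\quad\text{and}\quad
\frac{ct}{\sqrt{\log t}}\le\E R_t\le\frac{Ct}{\log\log t}.
\]
\end{theorem}

For simple random walk, these quantities are of order $\log t$ and $t/\log t$. A mean square displacement of order $t\sqrt{\log t}$ suggests that $\E\ell_t(0)$ is of order $\int_2^t{\rm d}u/(u\sqrt{\log u})\asymp\sqrt{\log t}$. We therefore expect the two bounds containing $\sqrt{\log t}$ to be sharp, but we do not prove this. Our arguments use the Gibbs measure in an essential way. They do not cover the flat initial profile or the discrete-time walk of \cite{APP}.

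\subsection{Strategies of the proof}

\textit{Recurrence.} Let $h_x(\varphi)$ be the probability of reaching the origin from $x$ before leaving $B_n$. The growth of the local time contributes a derivative in $\varphi$ to the generator. After integration by parts under $\mu$, this derivative cancels the asymmetry of the jump rates. It follows that the mean rate of escape from the origin equals the Dirichlet energy of $h$ in the variable $x$. The same rate can also be written as a pairing of $h$ with the gradient of any deterministic cut-off function $F$, and this pairing contains the drift.

We control the drift through its covariance. By the Brascamp--Lieb inequality, the covariance operator of the field $(r(\nabla_e\varphi))_e$ is bounded. As a result, the drift on an edge $e$ costs only the effective resistance between $e$ and the origin, which is logarithmic in the plane. The escape rate is then bounded by that of a network with conductances of order $\log|x|$. This network is still recurrent, because $\sum_k1/(k\log k)=\infty$.

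This way of bounding a capacity follows the Dirichlet principle for non-reversible Markov chains of Doyle \cite{Doyle} and of Gaudilli\`ere and Landim \cite{GL}. The latter authors used it to prove recurrence of planar cycle random walks. Our state space is infinite-dimensional, and we derive directly the two identities that we need.

\textit{Transience.} Reversing time and changing the sign of the profile preserves the stationary dynamics. This symmetry is called Yaglom reversibility in \cite{TTV,HTV}. We apply it to loops, and find that the law of the profile is dominated by $\mu$ at the moment when the local time at the origin reaches a given level $a$. If the walk has not left $B_n$ by then, the height of the origin relative to the boundary of $B_n$ has increased by exactly $a$. Thus $a$ cannot be much larger than the fluctuations of this height under $\mu$. These are at most of order one for $d\ge3$, and at most of order $\sqrt{\log n}$ for $d=2$.

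\section{The Gibbs measure and time reversal}\label{sec:gibbs}

We use the following form of the Brascamp--Lieb inequality \cite[Theorem~4.1]{BL}. Let $H\in C^2(\R^m)$ have a positive definite Hessian, and consider the probability measure with density proportional to $e^{-H}$. Then every $f\in C^1(\R^m)$ of finite variance satisfies
\begin{equation}\label{eq:BL}
\Var(f)\le\E\left[\sup_{g\ne0}\frac{(Df[g])^2}{D^2H[g,g]}\right].
\end{equation}

\begin{lemma}\label{lem:gibbs}
The sequence $(\mu_L)$ is tight, and $\mu$ has the following properties.
\begin{itemize}
\item[(i)] It is invariant under translations and under $\varphi\mapsto-\varphi$.
\item[(ii)] For every finite $A\subset\Z^d$, given the profile outside $A$, the values in $A$ have density proportional to $\exp(-\sum_{e\cap A\ne\varnothing}V(\nabla_e\varphi))$.
\item[(iii)] For every finitely supported function $\theta$ on edges,
\begin{equation}\label{eq:gauss}
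\E e^{\langle\theta,\nabla\varphi\rangle}\le e^{\|\theta\|^2/(2\kappa)}
\end{equation}
and
\begin{equation}\label{eq:cov}
\E\Big(\sum_e\theta_e\,r(\nabla_e\varphi)\Big)^2\le C\|\theta\|^2 .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Take $L$ so large that the support of $\theta$ embeds in the torus, and normalize profiles by $\varphi(0)=0$. The function $H=\sum_eV(\nabla_e\varphi)$ satisfies
\[
D^2H[g,g]=\sum_er'(\nabla_e\varphi)(\nabla_eg)^2\ge\kappa\|\nabla g\|^2,
\]
and its Hessian is unchanged when a linear function is added. By \eqref{eq:BL}, the second derivative of $u\mapsto\log\mu_L(e^{u\langle\theta,\nabla\varphi\rangle})$ is therefore at most $\|\theta\|^2/\kappa$. This function vanishes at $0$, and so does its first derivative, by symmetry. This proves \eqref{eq:gauss} for $\mu_L$. Tightness follows, and by (H2) we have $\mu_L(r'(\nabla_e\varphi))\le C$.

The function $f=\sum_e\theta_er(\nabla_e\varphi)$ has mean zero, since $r$ is odd. By the Cauchy--Schwarz inequality,
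\[
(Df[g])^2=\Big(\sum_e\theta_er'(\nabla_e\varphi)\nabla_eg\Big)^2\le D^2H[g,g]\sum_e\theta_e^2\,r'(\nabla_e\varphi).
\]
Hence \eqref{eq:BL} gives \eqref{eq:cov} for $\mu_L$. Both bounds pass to $\mu$ by Fatou's lemma. Properties (i) and (ii) hold on all sufficiently large tori. They pass to the limit because the conditional law in (ii) depends continuously on finitely many boundary values.
\end{proof}

By \eqref{eq:gauss} and (H2), the rates $w_{xy}(\varphi)$ have finite moments of all orders. For finitely supported $g:\Z^d\to\R$, define
\[
H_g(\varphi):=\sum_e\big(V(\nabla_e\varphi+\nabla_eg)-V(\nabla_e\varphi)\big).
\]
By Lemma~\ref{lem:gibbs}(ii) and a change of variables, every measurable $f\ge0$ satisfies
\begin{equation}\label{eq:shift}
\E\big[f(\varphi+g)e^{-H_g(\varphi)}\big]=\E f(\varphi).
\end{equation}

The next lemma reduces Theorems~\ref{thm:rec} and~\ref{thm:trans} to the case $\psi=0$.

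\begin{lemma}\label{lem:energy}
If $\|\nabla\psi\|<\infty$, then the law of $\varphi+\psi$ under $\mu$ is absolutely continuous with respect to $\mu$.
\end{lemma}

\begin{proof}
There are finitely supported functions $g_n$ with $\|\nabla g_n-\nabla\psi\|\to0$. Indeed, the component of $\nabla\psi$ orthogonal to all gradients of finitely supported functions is the gradient of a harmonic function. The discrete partial derivatives of that function are harmonic and square summable, so they vanish by the maximum principle.

By \eqref{eq:shift}, the law of $\varphi+g_n$ has relative entropy $\E H_{g_n}(\varphi)$ with respect to $\mu$. Let $M:=\sup_n\|\nabla g_n\|$. Since $\E r(\nabla_e\varphi)=0$, Taylor's formula gives
\[
\E H_{g_n}(\varphi)\le\frac{M^2}2\,\sup_e\E\sup_{|u|\le M}r'(\nabla_e\varphi+u),
\]
which is finite by (H2) and \eqref{eq:gauss}. Relative entropy is lower semicontinuous under weak convergence. Hence the law of $\varphi+\psi$ has finite relative entropy with respect to $\mu$.
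\end{proof}

The walk is defined a priori up to the time $\zeta\in(0,\infty]$ at which its jumps accumulate. The jumps cannot accumulate while it stays in a finite set, since the rates are then bounded on bounded time intervals. Every holding time is finite, because $w(u)\to\infty$ as $u\to\infty$. For $a>0$, let
\[
\sigma_a:=\inf\{t\ge0:\ell_t(0)>a\}.
\]
Part (i) of the following lemma is the stationarity found in \cite{HTV} for $d\ge3$. We give one proof for all three parts.

\begin{lemma}\label{lem:reversal}
The following statements hold under $\P$.
\begin{itemize}
\item[(i)] Almost surely $\zeta=\infty$. For every $t\ge0$, the profile $\tau_{X_t}\varphi_t$ has law $\mu$, and the expected number of jumps in $[0,t]$ is at most $Ct$.
\item[(ii)] For every $t\ge0$, the law of $\varphi_t$ is absolutely continuous with respect to $\mu$.
\item[(iii)] For every $a>0$ and every measurable $f\ge0$,
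\[
\E\big[f(\varphi_{\sigma_a})\1_{\{\sigma_a<\infty\}}\big]\le\E f(\varphi).
\]
\end{itemize}
\end{lemma}

\begin{proof}
\textit{Step 1.} We first compare a path with its reversal. A path $\gamma$ consists of vertices $x_0\sim x_1\sim\dots\sim x_n$ and holding times $u_0,\dots,u_n>0$. Let $t_i:=u_0+\dots+u_{i-1}$ be its jump times and $t:=u_0+\dots+u_n$ its duration. Let $\gamma_u$ be its position and $\ell^\gamma_u$ its local time at time $u$. Write $\varphi_u=\varphi+\ell_u^\gamma$, and define
\[
p(\gamma,\varphi):=\prod_{i=1}^nw_{x_{i-1}x_i}(\varphi_{t_i})\,
\exp\Big(-\int_0^t\sum_{y\sim\gamma_u}w_{\gamma_uy}(\varphi_u)\,{\rm d}u\Big).
\]
Under $P^\varphi_{x_0}$, this is the density, with respect to ${\rm d}u_0\cdots{\rm d}u_{n-1}$, of making the first $n$ jumps as in $\gamma$ and then staying at $x_n$ for longer than $u_n$.

Let $\bar\gamma$ be the reversed path. If it is run from the profile $-\varphi_t$, then its profile at time $t-u$ is $-\varphi_u$. Since $w_{yx}(-\varphi)=w_{xy}(\varphi)$, the products of jump rates in $p(\gamma,\varphi)$ and $p(\bar\gamma,-\varphi_t)$ coincide. The integrands in the two exponents differ by
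\[
\sum_{y\sim\gamma_u}r\big(\varphi_u(\gamma_u)-\varphi_u(y)\big)=\frac{\rm d}{{\rm d}u}H_{\ell^\gamma_u}(\varphi).
\]
Therefore
\begin{equation}\label{eq:ratio}
p(\gamma,\varphi)=e^{-H_{\ell^\gamma_t}(\varphi)}\,p(\bar\gamma,-\varphi-\ell_t^\gamma).
\end{equation}
Combining this with \eqref{eq:shift}, we obtain, for every measurable $f\ge0$,
\begin{equation}\label{eq:reversal}
\E\big[f(\varphi+\ell_t^\gamma)\,p(\gamma,\varphi)\big]=\E\big[f(\varphi)\,p(\bar\gamma,-\varphi)\big].
\end{equation}

\textit{Step 2.} We prove (i) and (ii). Sum and integrate \eqref{eq:reversal} over all paths from $0$ to $x$ of duration $t$. On the set $\{u_0+\dots+u_n=t\}$, the measures ${\rm d}u_0\cdots{\rm d}u_{n-1}$ and ${\rm d}u_1\cdots{\rm d}u_n$ agree. Hence
\begin{equation}\label{eq:fixed-time}
\E\big[f(\varphi_t)\1_{\{t<\zeta,\,X_t=x\}}\big]=\E\big[f(\varphi)\,P_x^{-\varphi}(t<\zeta,\,X_t=0)\big].
\end{equation}
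The last probability equals $P_0^{-\tau_x\varphi}(t<\zeta,\,X_t=-x)$. Apply \eqref{eq:fixed-time} to $f\circ\tau_x$, use the translation invariance of $\mu$, and sum over $x$. This gives
\begin{equation}\label{eq:substationary}
\E\big[f(\tau_{X_t}\varphi_t)\1_{\{t<\zeta\}}\big]=\E\big[f(\varphi)\,P_0^{-\varphi}(t<\zeta)\big]\le\E f(\varphi).
\end{equation}
Taking $f=\sum_{y\sim0}w_{0y}$ and integrating in time, we see that the expected number of jumps before $t\wedge\zeta$ is at most $Ct$. Thus $\zeta=\infty$ almost surely. By \eqref{eq:substationary}, the law of $\tau_{X_t}\varphi_t$ is then a probability measure dominated by $\mu$, so it equals $\mu$. Part (ii) follows by taking $f$ in \eqref{eq:fixed-time} to be the indicator of a $\mu$-null set.

\textit{Step 3.} We prove (iii). On $\{\sigma_a<\infty\}$, the trajectory up to time $\sigma_a$ is almost surely a path with
\[
x_0=x_n=0\quad\text{and}\quad\sum_{i:\,x_i=0}u_i=a.
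\]
Its density is $p(\gamma,\varphi)$ with respect to ${\rm d}u_0\cdots{\rm d}u_{n-1}$. Reversal preserves this set of paths. It also preserves this measure, since $u_0$ and $u_n$ both appear in the constraint with coefficient one. Summing and integrating \eqref{eq:reversal} over these paths, we get
\[
\E\big[f(\varphi_{\sigma_a})\1_{\{\sigma_a<\infty\}}\big]=\E\big[f(\varphi)\,P_0^{-\varphi}(\sigma_a<\infty)\big]\le\E f(\varphi).\qedhere
\]
\end{proof}

By Lemma~\ref{lem:reversal}(i) and the Markov property of $(X_t,\varphi_t)$, the process $(X_t)$ has stationary increments under $\P$.

\section{Recurrence}\label{sec:recurrence}

Fix $n\ge1$, and let $T_n:=\inf\{t\ge0:X_t\notin B_n\}$. Define
\[
h_x(\varphi):=P_x^\varphi(X_t=0\text{ for some }t<T_n),\qquad
\capa_n:=\sum_{y\sim0}\E\big[w_{0y}(1-h_y)\big].
\]
Thus $h_0=1$, $h_x=0$ for $x\notin B_n$, and $\capa_n$ is the mean rate of escape from the origin. For an edge $e=(x,y)$, write
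\[
\nabla_eh:=h_y-h_x,\qquad \bar h_e:=\frac{h_x+h_y}2,\qquad r_e:=r(\nabla_e\varphi),\qquad s_e:=s(\nabla_e\varphi).
\]
The first lemma gives two expressions for $\capa_n$. It holds in every dimension.

\begin{lemma}\label{lem:identities}
We have
\begin{equation}\label{eq:energy}
\capa_n=\sum_e\E\big[s_e(\nabla_eh)^2\big].
\end{equation}
Moreover, for every deterministic $F:\Z^d\to\R$ with $F(0)=1$ and $F=0$ outside $B_n$,
\begin{equation}\label{eq:pairing}
\capa_n=\sum_e\nabla_eF\;\E\big[s_e\nabla_eh-r_e(\bar h_e-1)\big].
\end{equation}
\end{lemma}

\begin{proof}
\textit{Step 1.} We establish an integration by parts formula. Let $\delta_x$ be the indicator function of $\{x\}$. Call a family $f=(f_x)_{x\in\Z^d}$ of bounded measurable functions of the profile \textit{admissible} if only finitely many $f_x$ are nonzero, and if for each $x$ there is a measurable function $\partial f_x$ such that
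\[
f_x(\varphi+u\delta_x)-f_x(\varphi)=\int_0^u\partial f_x(\varphi+v\delta_x)\,{\rm d}v
\quad\text{for all $\varphi$ and $u$},
\]
with $|\partial f_x|$ bounded by a constant multiple of $\sum_{y\sim x}w_{xy}$. For such a family, define
\[
(\mathcal Lf)_x:=\partial f_x+\sum_{y\sim x}w_{xy}(f_y-f_x).
\]
Given the profile outside $\{x\}$, the value $\varphi(x)$ has density proportional to $\exp(-\sum_{y\sim x}V(\varphi(x)-\varphi(y)))$. Integrate by parts in this variable. The boundary terms vanish because $f_x$ is bounded, and we obtain
\[
\E\,\partial f_x=\E\Big[f_x\sum_{y\sim x}r(\varphi(x)-\varphi(y))\Big]=\E\Big[f_x\sum_{y\sim x}(w_{xy}-w_{yx})\Big].
\]
Consequently,
\begin{equation}\label{eq:invariance}
\sum_x\E(\mathcal Lf)_x=\sum_x\sum_{y\sim x}\E\big[w_{xy}f_y-w_{yx}f_x\big]=0.
\end{equation}

\textit{Step 2.} We show that $h$ is admissible and that $(\mathcal Lh)_x=0$ for $x\in B_n\setminus\{0\}$. Fix such an $x$ and a profile $\varphi$, and set
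\[
\Lambda(v):=\sum_{y\sim x}w_{xy}(\varphi+v\delta_x),\qquad
J(v):=\sum_{y\sim x}(w_{xy}h_y)(\varphi+v\delta_x).
\]
Conditioning on the first jump, we have
\[
h_x(\varphi+u\delta_x)=\int_u^\infty\exp\Big(-\int_u^v\Lambda(v')\,{\rm d}v'\Big)J(v)\,{\rm d}v.
\]
This function of $u$ is locally absolutely continuous, and its derivative is $\Lambda(u)h_x(\varphi+u\delta_x)-J(u)$ almost everywhere. We may therefore take $\partial h_x=\sum_{y\sim x}w_{xy}(h_x-h_y)$, which gives $(\mathcal Lh)_x=0$. At all other vertices $h_x$ is constant, and we take $\partial h_x=0$. In particular, $\E(\mathcal Lh)_0=-\capa_n$.

\textit{Step 3.} The families $(h_x^2)_x$ and $(F(x)h_x)_x$ are admissible, and
\begin{align*}
(\mathcal L(h^2))_x&=2h_x(\mathcal Lh)_x+\sum_{y\sim x}w_{xy}(h_y-h_x)^2,\\
(\mathcal L(Fh))_x&=F(x)(\mathcal Lh)_x+\sum_{y\sim x}w_{xy}h_y\,(F(y)-F(x)).
\end{align*}
In both lines, the first term on the right vanishes unless $x=0$. Applying \eqref{eq:invariance} to the first line and using $w_{xy}+w_{yx}=2s_e$, we get \eqref{eq:energy}. Applying it to the second line, we get
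\[
\capa_n=\sum_{e=(x,y)}\nabla_eF\;\E\big[w_{xy}h_y-w_{yx}h_x\big].
\]
For $e=(x,y)$, we have $w_{xy}=s_e-r_e/2$ and $w_{yx}=s_e+r_e/2$. Hence $w_{xy}h_y-w_{yx}h_x=s_e\nabla_eh-r_e\bar h_e$. Since $\E r_e=0$, this proves \eqref{eq:pairing}.
\end{proof}

From now until the end of this section, $d=2$. We use the standard logarithmic bound on effective resistances in boxes of $\Z^2$, together with Thomson's principle; see \cite[Chapter~2]{LP}. They show that for each $x$ there is a finitely supported function $\theta^x$ on edges, namely a unit flow from $0$ to $x$, such that
\begin{equation}\label{eq:flow}
g(x)-g(0)=\langle\theta^x,\nabla g\rangle\ \text{ for all }g:\Z^2\to\R,
\qquad\|\theta^x\|^2\le C\log(2+|x|).
\end{equation}

\begin{lemma}\label{lem:capacity}
Let $d=2$. For every $n\ge1$,
\[
\capa_n\le\frac{C}{\log\log(n+3)}.
\]
\end{lemma}

\begin{proof}
Let $|e|$ be the smaller of the norms of the two endpoints of $e$.

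\textit{Step 1.} We prove that every $F$ as in Lemma~\ref{lem:identities} satisfies
\begin{equation}\label{eq:dirichlet}
\capa_n\le C\,Q(F),\quad\text{where}\quad Q(F):=\sum_e(\nabla_eF)^2\log(2+|e|).
\end{equation}
By the Cauchy--Schwarz inequality, \eqref{eq:energy} and $\E s_e\le C$,
\begin{equation}\label{eq:symmetric-part}
\Big|\sum_e\nabla_eF\;\E[s_e\nabla_eh]\Big|\le C\sqrt{Q(F)\capa_n}.
\end{equation}
For $e=(x,y)$, let $\theta^e:=(\theta^x+\theta^y)/2$. By \eqref{eq:flow}, we have $\bar h_e-1=\langle\theta^e,\nabla h\rangle$ and $\|\theta^e\|^2\le C\log(2+|e|)$. Interchanging two finite sums, we obtain
\[
\sum_e\nabla_eF\;r_e(\bar h_e-1)=\sum_{b}\Xi_b\,\nabla_bh,
\quad\text{where}\quad
\Xi_b:=\sum_e\theta^e_b\,\nabla_eF\;r_e
\]
and $b$ runs over all edges. The coefficients $\theta_b^e\nabla_eF$ are deterministic, so \eqref{eq:cov} applies to each $\Xi_b$. Hence
\[
\sum_b\E\,\Xi_b^2\le C\sum_b\sum_e(\theta_b^e)^2(\nabla_eF)^2=C\sum_e\|\theta^e\|^2(\nabla_eF)^2\le C\,Q(F).
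\]
Since $\inf s>0$, it follows from \eqref{eq:energy} that
\begin{equation}\label{eq:gradient}
\E\|\nabla h\|^2\le C\capa_n.
\end{equation}
Another application of the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:drift-part}
\Big|\sum_e\nabla_eF\;\E[r_e(\bar h_e-1)]\Big|\le C\sqrt{Q(F)\capa_n}.
\end{equation}
Substituting \eqref{eq:symmetric-part} and \eqref{eq:drift-part} into \eqref{eq:pairing}, and using $\capa_n<\infty$, we obtain \eqref{eq:dirichlet}.

\textit{Step 2.} We now choose $F$. Let
\[
a_k:=\frac1{(k+2)\log(k+2)},\qquad S_n:=\sum_{k=0}^na_k\ge\log\log(n+3),\qquad
F(x):=\frac1{S_n}\sum_{k=|x|}^na_k .
\]
Then $F(0)=1$ and $F=0$ outside $B_n$. If $\nabla_eF\ne0$, then $e$ joins $\{|x|=k\}$ to $\{|x|=k+1\}$ for some $0\le k\le n$. There are $4(2k+1)$ such edges, and $|\nabla_eF|=a_k/S_n$ on each of them. Therefore
\[
Q(F)\le\frac8{S_n^2}\sum_{k=0}^n(k+2)\log(k+2)\,a_k^2=\frac8{S_n},
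\]
and the lemma follows from \eqref{eq:dirichlet}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rec}]
By Lemma~\ref{lem:energy}, we may assume that $\psi=0$. Fix $x\in\Z^2$. By \eqref{eq:flow}, \eqref{eq:gradient} and Lemma~\ref{lem:capacity},
\[
\E\big[P_x^\varphi(X\text{ never visits }0)^2\big]\le\E(1-h_x)^2\le\|\theta^x\|^2\,\E\|\nabla h\|^2\le\frac{C\log(2+|x|)}{\log\log(n+3)}.
\]
The left-hand side does not depend on $n$, so it is zero. Since $\mu$ is translation invariant, the set
\[
\Omega_0:=\big\{\varphi:P_x^\varphi(X\text{ visits }y)=1\text{ for all }x,y\in\Z^2\big\}
\]
has $\mu$-measure one. By Lemma~\ref{lem:reversal}(i) and (ii), $\P$-almost surely the walk is defined for all times and $\varphi_k\in\Omega_0$ for every integer $k\ge0$. By the Markov property of $(X_t,\varphi_t)$ at time $k$, every vertex is almost surely visited at some time $t\ge k$. This holds for all $k$, so the walk is recurrent under $\P$. By Fubini's theorem, it is recurrent under $P_0^\varphi$ for $\mu$-almost every $\varphi$.
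\end{proof}

\section{Transience}\label{sec:transience}

Let $\Delta g(x):=\sum_{y\sim x}(g(y)-g(x))$. Let $G_n$ be the function which vanishes outside $B_n$ and satisfies $-\Delta G_n=\delta_0$ in $B_n$. Up to a factor $2d$, it is the Green function of simple random walk killed on leaving $B_n$. Thus $G_n(0)\le C\log(n+1)$ if $d=2$, and $G_n(0)\le C$ if $d\ge3$.

The next lemma holds in every dimension. It says that the time spent at the origin before leaving $B_n$ is at most of order $\sqrt{G_n(0)}$.

\begin{lemma}\label{lem:tail}
For all $n\ge1$ and $a>0$,
\[
\P\big(\ell_{T_n}(0)>a\big)\le2\exp\Big(-\frac{\kappa a^2}{8G_n(0)}\Big).
\]
\end{lemma}

\begin{proof}
Define $Y(\varphi):=\langle\nabla G_n,\nabla\varphi\rangle$. Summation by parts shows that $Y(g)=g(0)$ whenever $g$ vanishes outside $B_n$. In particular, $\|\nabla G_n\|^2=G_n(0)$. By \eqref{eq:gauss}, the exponential Markov inequality and symmetry,
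\[
\mu(Y\le-a/2)=\mu(Y\ge a/2)\le\exp\Big(-\frac{\kappa a^2}{8G_n(0)}\Big).
\]
On $\{\ell_{T_n}(0)>a\}$ we have $\sigma_a<T_n$, so $\ell_{\sigma_a}$ vanishes outside $B_n$. On this event,
\[
Y(\varphi_{\sigma_a})-Y(\varphi)=\ell_{\sigma_a}(0)=a .
\]
Hence
\[
\P\big(\ell_{T_n}(0)>a\big)\le\P\big(Y(\varphi)\le-a/2\big)+\P\big(\sigma_a<\infty,\ Y(\varphi_{\sigma_a})\ge a/2\big).
\]
By Lemma~\ref{lem:reversal}(iii), the last probability is at most $\mu(Y\ge a/2)$.
\end{proof}

We also need a relation between the range and the local time. Since the increments are stationary,
\[
\E\sum_x\ell_t(x)^2=2\int_0^t\!\!\int_u^t\P(X_v=X_u)\,{\rm d}v\,{\rm d}u\le2t\,\E\ell_t(0).
\]
Moreover, $t=\sum_x\ell_t(x)\le R_t^{1/2}\big(\sum_x\ell_t(x)^2\big)^{1/2}$. Taking expectations and applying the Cauchy--Schwarz inequality, we obtain
\begin{equation}\label{eq:range-local}
\E R_t\cdot\E\ell_t(0)\ge t/2 .
\end{equation}

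\begin{proof}[Proof of Theorem~\ref{thm:trans}]
Since $\zeta=\infty$, we have $T_n\to\infty$ almost surely. Letting $n\to\infty$ in Lemma~\ref{lem:tail} gives the tail bound for $\ell_\infty(0)$. In particular $\E\ell_\infty(0)\le C$, and \eqref{eq:range-local} gives $\E R_t\ge ct$.

It remains to prove transience. By Lemma~\ref{lem:energy}, we may assume that $\psi=0$. Since the increments are stationary, almost surely $\ell_\infty(X_t)<\infty$ for all rational $t\ge0$. Every visited vertex is occupied at some rational time, so almost surely $\ell_\infty(x)<\infty$ for all $x$. It follows that, for each edge, the jump rates across it are almost surely bounded in time. Hence, for every $x$,
\[
\int_0^\infty\1_{\{X_t=x\}}\sum_{y\sim x}w_{xy}(\varphi_t)\,{\rm d}t<\infty\quad\text{a.s.}
\]
This integral is the compensator of the number of jumps from $x$, so that number is almost surely finite. All holding times are finite, and thus the set of times spent at any given vertex is bounded. Therefore $|X_t|\to\infty$ almost surely under $\P$, and so also under $P_0^\varphi$ for $\mu$-almost every $\varphi$.
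\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:range}]
By \eqref{eq:range-local}, the two lower bounds follow from the two upper bounds.

\textit{Step 1.} We bound the local time. Let $n:=\lceil t^2\rceil$. Leaving $B_n$ takes more than $n$ jumps, so $\P(T_n\le t)\le C/t$ by Lemma~\ref{lem:reversal}(i) and Markov's inequality. Using Lemma~\ref{lem:tail}, we get
\[
\E\ell_t(0)\le\E\ell_{T_n}(0)+t\,\P(T_n\le t)\le C\sqrt{G_n(0)}+C\le C\sqrt{\log t}.
\]

\textit{Step 2.} We bound the range. Now let $n:=\lceil t^{1/4}\rceil$. Call a jump from a vertex $x$ an \textit{escape} if the walk then leaves $x+B_n$ before returning to $x$. Let $N_t$ be the number of escapes that start in $[0,t]$. If the walk jumps from $x$ to $x+y$ at time $u$, then, by the strong Markov property, this jump is an escape with conditional probability at most $1-h_y(\tau_x\varphi_u)$. By the compensation formula and Lemma~\ref{lem:reversal}(i),
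\[
\E N_t\le\int_0^t\E\Big[\sum_{y\sim0}\big(w_{0y}(1-h_y)\big)(\tau_{X_u}\varphi_u)\Big]{\rm d}u=t\capa_n .
\]
If $x$ has been visited by time $t$ and $X_t\notin x+B_n$, then the last jump from $x$ in $[0,t]$ is an escape. Hence $R_t\le(2n+1)^2+N_t$. By Lemma~\ref{lem:capacity},
\[
\E R_t\le C\sqrt t+t\capa_n\le\frac{Ct}{\log\log t}.\qedhere
\]
\end{proof}

\begin{remark}\label{rem:lamperti}
The assumption $\|\nabla\psi\|<\infty$ cannot be dropped from Theorem~\ref{thm:rec}. Let $d=2$ and $r(u)=\kappa u$. An example is $w(u)=u+\sqrt{1+u^2}$, with $\kappa=2$. Fix $\rho>0$, and let $\psi$ be the multiple of the potential kernel of $\Z^2$ for which $-\Delta\psi=\rho\delta_0$. Then $\psi(x)=-\frac\rho{2\pi}\log|x|+O(1)$, which corresponds to an outward drift of order $\rho/|x|$. For finitely supported $g$,
\[
H_g(\varphi+\psi)=H_g(\varphi)+\kappa\langle\nabla\psi,\nabla g\rangle=H_g(\varphi)+\kappa\rho\,g(0).
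\]
By \eqref{eq:ratio} and \eqref{eq:shift}, every path $\gamma$ with local time $a$ at the origin satisfies
\[
\E\,p(\gamma,\varphi+\psi)=e^{-\kappa\rho a}\,\E\,p(\bar\gamma,-\varphi-\psi).
\]
Summing and integrating over loops as in Step~3 of the proof of Lemma~\ref{lem:reversal}, we obtain
\[
\E\,P_0^{\varphi+\psi}(\sigma_a<\zeta)\le e^{-\kappa\rho a}.
\]
Thus, for $\mu$-almost every $\varphi$, the walk with initial profile $\varphi+\psi$ almost surely spends only a finite time at the origin.
\end{remark}

\end{document}
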